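# Every Gaussian maximum is a randomly shifted Gumbel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the maximum of a centered Gaussian vector in $\mathbb R^N$ with arbitrary covariance. We prove that $2\log N\cdot\log M_+$ is within $C(\log N)^{-1/3}$, in total variation, of a standard Gumbel variable plus an independent shift. The randomly shifted Gumbel law, previously established for particular correlation structures, therefore needs no correlation assumption at all. We deduce the sharp constants in the variance and scale-free anti-concentration bounds for Gaussian maxima, and show that minimal variance forces the Gumbel law. We also settle a conjecture of Heiny, Jiang, Pham and Qi.

## 1. Introduction

Throughout, $X=(X_1,\dots,X_N)$ is a centered Gaussian vector, $N\ge2$, and
$$M=\max_i X_i,\qquad M_+=\max(M,0),\qquad L=2\log N .$$
The maximizing index is $J$, with ties broken uniformly at random. The variable $G$ is standard Gumbel: $P(G\le x)=\exp(-e^{-x})$. We write $\bar\Phi=1-\Phi$ for the normal tail and define $t_N$ by $N\bar\Phi(t_N)=1$. For independent standard normals, $\sqrt L\,(M-t_N)\Rightarrow G$. How much of this law survives arbitrary dependence?

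### Previous results

*Structured covariances.* For stationary sequences with correlations $r_n$, the Gumbel law holds if $r_n\log n\to0$ (Berman [2]). If $r_n\log n\to c\in(0,\infty)$, an independent normal shift appears (Mittal–Ylvisaker [14]).

Randomly shifted Gumbel limits are also known for branching Brownian motion [11], branching random walks [1], the planar free field [4], and classes of log-correlated fields [9, 13, 19]. These proofs use a tree or multiscale structure.

Heiny, Jiang, Pham and Qi [10] studied a field $(X_{ij})_{i<j\le n}$ that arises from interpoint distances and sample covariances. Its variances are one. Two entries have correlation $r\le1/2$ if they share an index, and are uncorrelated otherwise. They proved the Gumbel law for $1-2r\gg\log\log n/\sqrt{\log n}$ and found non-Gumbel limits when $(1-2r)\log n$ converges.

*Arbitrary covariances.* Here the known results are inequalities.

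- For unit variances, the density of $M$ is $O(\sqrt{\log N})$ and $\operatorname{Var}M\ge c/\log N$ [6, 8, 16].
- Vijaykumar [20] proved, for every covariance and $N\ge3$, that the density satisfies $tf(t)\le4\log N$ for $t>0$, and that $\sqrt{\operatorname{Var}M}\ge EM/(15\log N)$.
- Mulgund [15] proved that the regular simplex maximizes $M$ stochastically among unit-variance vectors.

### New results

**Theorem 1.** There is an absolute constant $C$ with the following property. For every centered Gaussian vector in $\mathbb R^N$ there is a random pair $(J',R)$, independent of $G$ and with $R\ge0$, such that
$$d_{TV}\Big((J,M_+),\ (J',Re^{G/L})\Big)\le C(\log N)^{-1/3}.$$

The variances may be unequal and the covariance may be singular. Independent coordinates show that $L$ cannot be replaced by $(1-\varepsilon)L$.

**Corollary 2 (limit laws).** Take any sequence of centered Gaussian vectors with $N\to\infty$, and any centering constants $m>0$. Every subsequence has a further subsequence along which
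$$P\Big(\frac Lm(M-m)\le x\Big)\to E\exp(-\Lambda e^{-x})\qquad(x\in\mathbb R)$$
for some random $\Lambda\in[0,\infty]$. In particular, every weak limit on $\mathbb R$ is the law of $G+S$ with $S$ independent of $G$.

Here are some instances.

- Suppose only that $M/\sqrt{2\log N}\to1$ in probability. Then every weak limit of $\sqrt{2\log N}\,(M-m)$ is a randomly shifted Gumbel law. By [17], this covers every stationary unit-variance sequence with $r_n\to0$.
- For log-correlated fields on boxes in $\mathbb Z^d$, the bounded-error hypotheses (A.0) and (A.1) of [9] give tightness of $M-EM$. Every limit point is then of the form $(G+S)/\sqrt{2d}$.
- The non-Gumbel limits of [10] are randomly shifted Gumbel laws. At $r=1/2$ this can be checked directly. The rescaled limit is the sum $\eta_1+\eta_2$ of the top two points of a Poisson process of intensity $e^{-x}dx$, and
$$Ee^{-s(\eta_1+\eta_2)}=\frac{\Gamma(2+2s)}{1+s}=\Gamma(1+s)\cdot\frac1{1+s}\cdot\frac{4^s\,\Gamma(3/2+s)}{\Gamma(3/2)} .$$
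All three factors are Laplace transforms of probability laws, and the first is that of $G$.
- By [7, Corollary 1], Corollary 2 also holds for normalized sums of $n$ independent centered vectors with entries bounded by $B$. This requires only that the sums have unit variances and $B^2(\log N)^3\log n=o(n)$.

**Corollary 3.**

(a) For unit variances, $\sqrt L\,(M-t_N)\Rightarrow G$ if and only if $P(M\le t_N)\to e^{-1}$.

(b) For every covariance and every $q>0$, there is a random $\Lambda\ge0$ with
$$\sup_{s>0}\Big|E\exp\Big(-s\sum_i(X_i)_+^q\Big)-E\exp(-\Lambda s^{L/q})\Big|\le CL^{-1/3}.$$

For $q>L$, the second transform in (b) is that of a positive $(L/q)$-stable variable times an independent factor. So the "freezing" of partition functions, familiar from log-correlated models, also holds for every covariance.

**Theorem 4 (sharp constants).** As $N\to\infty$, the following hold uniformly in the covariance.

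(a) The density of $M$ on $(0,\infty)$ satisfies $tf(t)\le(2/e+o(1))\log N$ almost everywhere.

(b) $\operatorname{Var}M\ge(\pi^2/6-o(1))\,(EM/L)^2$.

(c) If all variances are one, then
$$\operatorname{Var}M\ge\frac{\pi^2-o(1)}{12\log N}.$$
Any sequence attaining this bound asymptotically satisfies $\sqrt L\,(M-EM)\Rightarrow G-EG$.

Independent standard normals attain all three constants.

Finally, [10, Remark 3.2] conjectures that the limit theorem for independent coordinates persists for their field up to the scale $1-2r\asymp1/\log n$. The Gumbel shape does persist, but the centering changes earlier.

**Theorem 5.** For the field of [10], put $N=\binom n2$, $\delta=1-2r$ and $\theta_n=2\Phi(\delta\sqrt{\log n})-1$. If $\delta\log n\to\infty$, then
$$2\sqrt{\log n}\,(M-t_N)-\log\theta_n\Rightarrow G .$$
Moreover, $2\sqrt{\log n}\,(M-t_N)\Rightarrow G$ if and only if $\delta\sqrt{\log n}\to\infty$.

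Theorem 1 describes the maximum at relative scale $1/\log N$. It does not assert tightness at that scale or identify the shift, since both depend on the model. We do not claim that the exponent $1/3$ is optimal.

### Idea of the proof

The Gumbel law is the limit of $\sum_{n\le k}E_n/n-\log k$, where the $E_n$ are independent standard exponentials. We split these exponentials off the law of $M$ one at a time.

Consider the cone on which a given set of at most $n$ coordinates tie for the maximum. Integration by parts in the direction of its Gaussian barycenter $b$ splits off an exponential of rate about $|b|^2$, or of any larger rate. What remains is a *positive* combination of the same cone and its facets.

The cone has mass at most $e^{-|b|^2/2}$, and at most $N^n$ cones are involved at step $n$. Outside negligible mass, $|b|^2$ is therefore at most about $nL$. These are exactly the Gumbel rates.

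Descending through the faces of a polyhedron recalls Rogers's dissection of Voronoi cells and the exponential spacings of lasso knots [12]. The choice of the barycenter as direction is what removes all assumptions on the covariance.

## 2. Splitting off exponentials

We identify densities with measures. We write $\|\cdot\|$ for the total variation norm, $\delta_y$ for a point mass, and $\mathcal E_\lambda$ for the exponential law of rate $\lambda$. Constants $C$ are absolute in Sections 2–4.

In this section $X$ is nonsingular. Write $X_i=\langle v_i,g\rangle$, where $v_1,\dots,v_N$ is a basis of $\mathbb R^N$ and $g$ is standard Gaussian. Put $M(x)=\max_i\langle v_i,x\rangle$. For nonempty $A\subset\{1,\dots,N\}$ define
$$F_A=\{x:\langle v_i,x\rangle=M(x)\text{ for all }i\in A\}.$$
This is a convex cone of dimension $N-|A|+1$. Its facets are the cones $F_{A\cup j}$ with $j\notin A$, and $M$ is linear and nonconstant on it.

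Let $\gamma_A$ be the standard Gaussian measure on the span of $F_A$, restricted to $F_A$. Let $p_A$ be the density of the image measure $M_\#\gamma_A$. We write $i$ for $\{i\}$, so that
$$p_i(t)\,dt=P(J=i,\ M\in dt).$$

**Lemma 6.** If $w\in F_A$ and $M(w)=1$, then, in the sense of distributions,
$$p_A'=-M_\#\big(\langle w,x\rangle\gamma_A\big)+\sum_{j\notin A}d_j\,p_{A\cup j},\qquad0\le d_j\le|w|.$$
In particular, $p_A$ is absolutely continuous.

*Proof.* Let $\phi_A$ be the standard Gaussian density on the span of $F_A$, and let $\psi\in C_c^\infty(\mathbb R)$. In the relative interior of $F_A$,
$$\operatorname{div}\big(\psi(M)\phi_A\,w\big)=\big(\psi'(M)-\psi(M)\langle w,x\rangle\big)\phi_A .$$
Let $n_j$ be the outer unit normal of the facet $F_{A\cup j}$ within this span. Since $w\in F_A$, we have $\langle w,n_j\rangle\le0$. On that facet, $\phi_A=\phi_{A\cup j}/\sqrt{2\pi}$. The divergence theorem gives the formula with $d_j=-\langle w,n_j\rangle/\sqrt{2\pi}$. ∎

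We now localize to values of $M$ just above $1$. Put
$$K=\sqrt L,\qquad\omega(t)=e^{-K(t-1)}\mathbf 1_{t\ge1},\qquad u_A=\omega p_A .$$
Then $\|u_A\|>0$. Define a probability measure and its barycenter by
$$\nu_A=\frac{\omega(M)\,\gamma_A}{\|u_A\|},\qquad b_A=\int x\,d\nu_A .$$
By convexity of $F_A$ and linearity of $M$ on it, $b_A\in F_A$ and $M(b_A)\ge1$.

We need two standard facts. Since $\omega\le1$, Jensen's inequality gives
$$e^{|b_A|^2}\le\int e^{\langle b_A,x\rangle}d\nu_A\le e^{|b_A|^2/2}/\|u_A\|,$$
and hence
$$\|u_A\|\le e^{-|b_A|^2/2}.\tag{1}$$
Also, $\nu_A$ has a log-concave density with respect to a standard Gaussian measure. The Brascamp–Lieb inequality [5] therefore gives
$$\operatorname{Var}_{\nu_A}\langle w,x\rangle\le|w|^2\quad\text{for all }w.\tag{2}$$

For $\lambda\ge1$, call $A$ **$\lambda$-admissible** if some $w\in F_A$ satisfies
$$M(w)=1,\qquad|w|^2\le\lambda,\qquad0\le\langle w,b_A\rangle\le\lambda-K .$$
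Set $\lambda_*=L+2K$. If $|b_A|^2\le n(L+K)$ for an integer $n\ge1$, then $w=b_A/M(b_A)$ shows that $A$ is $n\lambda_*$-admissible. So (1) implies
$$A\text{ is not }n\lambda_*\text{-admissible}\quad\Longrightarrow\quad\|u_A\|\le N^{-n}e^{-nK/2}.\tag{3}$$

**Lemma 7.** If $A$ is $\lambda$-admissible, then
$$u_A=\mathcal E_\lambda*\Big(c\,u_A+\sum_{j\notin A}c_ju_{A\cup j}+\beta\delta_1+r\Big),$$
where $c,c_j\in[0,1]$, $\beta\ge0$, $\int r=0$ and $\|r\|\le\lambda^{-1/2}\|u_A\|$.

*Proof.* Take $w$ as in the definition of admissibility. Since $\omega'=\delta_1-K\omega$, Lemma 6 gives
$$u_A'=-\big(K+\langle w,b_A\rangle\big)u_A+\sum_{j\notin A}d_ju_{A\cup j}+p_A(1)\delta_1-\|u_A\|\,M_\#\big(\langle w,x-b_A\rangle\nu_A\big).$$
The last term has integral zero, and by (2) its norm is at most $|w|\,\|u_A\|$. Substitute this into the identity
$$u_A=\mathcal E_\lambda*(u_A+u_A'/\lambda).$$
The coefficients are $c=1-(K+\langle w,b_A\rangle)/\lambda$ and $c_j=d_j/\lambda$. They lie in $[0,1]$ by admissibility. ∎

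**Proposition 8.** Let $k\ge1$ and $\lambda_1\ge1$, and put $\lambda_n=n\lambda_*$ for $n\ge2$. Define
$$P_n=\mathcal E_{\lambda_1}*\dots*\mathcal E_{\lambda_n},\qquad\tau=2\sum_{n\le k}\lambda_n^{-1}.$$
Let $\kappa_i=0$ if $\{i\}$ is $\lambda_1$-admissible, and $\kappa_i=\|u_i\|$ otherwise. For each $i$ there is a nonnegative measure $f_i$ on $[1,\infty)$ with $\|f_i\|\le\|u_i\|$ and
$$\|u_i-P_k*f_i\|\le3\|u_i\|\sum_{n\le k}\lambda_n^{-1/2}+2\int_1^{1+\tau}u_i+3\kappa_i+\frac{Ce^{-K/2}}N .$$

*Proof.* Starting from $h_0=u_i$, we construct functions
$$h_n=\sum_Ac_{n,A}u_A,\qquad c_{n,A}\ge0,\qquad\sum_Ac_{n,A}\le N^n,\qquad\|h_n\|\le\|u_i\|.$$
Given $h_{n-1}$, let $z_n$ be the sum of its terms that are not $\lambda_n$-admissible. Apply Lemma 7 to all the other terms and collect the results:
$$h_{n-1}=\mathcal E_{\lambda_n}*(h_n+\beta_n\delta_1+r_n)+z_n.\tag{4}$$

Each term produces at most $N$ terms, with coefficients multiplied by numbers in $[0,1]$. This proves the bound on $\sum_Ac_{n,A}$. Since $\beta_n\ge0$, $z_n\ge0$ and $\int r_n=0$, integrating (4) gives $\|h_n\|\le\|h_{n-1}\|$.

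The errors satisfy $\|r_n\|\le\lambda_n^{-1/2}\|u_i\|$ and $\|z_1\|=\kappa_i$. For $n\ge2$, (3) gives
$$\|z_n\|\le N^{n-1}N^{-n}e^{-nK/2}.$$
Iterating (4), we obtain
$$u_i=P_k*h_k+\sum_{n\le k}\beta_n\,P_n*\delta_1+\rho,\tag{5}$$
where
$$\|\rho\|\le\|u_i\|\sum_{n\le k}\lambda_n^{-1/2}+\kappa_i+Ce^{-K/2}/N .$$

By Markov's inequality, $P_n[0,\tau]\ge1/2$ for $n\le k$. Evaluating (5) on $[1,1+\tau]$ therefore gives
$$\sum_{n\le k}\beta_n\le2\int_1^{1+\tau}u_i+2\|\rho\|.$$
Take $f_i=h_k$. ∎

## 3. Proof of Theorem 1

We may assume that $N$ is large. Let $Q$ be the Markov kernel on $(0,\infty)$ that sends $y$ to the law of $ye^{G/L}$. For a finite measure $\mu$ on $(0,\infty)$, put
$$\Delta(\mu)=\inf_{\pi\ge0}\|\mu-Q\pi\|.$$
This is the distance to a dilation-invariant convex cone. It is therefore sublinear, $1$-Lipschitz and invariant under dilations.

Let $\mu_i$ be the restriction of $P(J=i,\ M\in\cdot)$ to $(0,\infty)$. It suffices to prove
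$$\sum_i\Delta(\mu_i)\le CL^{-1/3}.\tag{6}$$
Indeed, choose nearly optimal measures $\pi_i$ and normalize each to have the mass of $\mu_i$. This at most doubles the error. Add to $\pi_i$ an atom at zero of mass $P(J=i,\ M\le0)$. The resulting measures define the law of $(J',R)$.

In Steps 1–3, $X$ is nonsingular.

**Step 1: from exponentials to the Gumbel law.** Use Proposition 8 with $\lambda_1=\lambda_*$ and $k=\lceil L^{1/3}\rceil$. Then, using (3) for the last bound,
$$\sum_{n\le k}\lambda_n^{-1/2}\le CL^{-1/3},\qquad\tau\le\frac{C\log L}L,\qquad\kappa_i\le\frac{e^{-K/2}}N .$$
By Rényi's representation, $P_k$ is the law of $H_k/\lambda_*$, where $H_k$ is the maximum of $k$ independent standard exponentials. We use three elementary estimates:
$$d_{TV}(H_k-\log k,G)\le\frac1k,\qquad d_{TV}(aG,G)\le C(a-1)\ \ (a\ge1),\qquad d_{TV}\big(L(e^{G/L}-1),G\big)\le\frac CL .$$

For the first, $ke^{-H_k}$ has density $(1-x/k)^{k-1}\le e^{1/k}e^{-x}$ on $(0,k)$, while $e^{-G}$ is standard exponential. For the other two, the Gumbel density $\varphi$ satisfies $\varphi+|\varphi'|\le Ce^{-|x|}$. The second estimate follows by differentiating $a^{-1}\varphi(x/a)$ in $a$. For the third, put $T(x)=L(e^{x/L}-1)$. Then
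$$|\varphi(T(x))T'(x)-\varphi(x)|\le C(1+x^2)e^{-|x|}/L\quad\text{for }|x|\le\sqrt L,$$
and $P(|G|>\sqrt L)\le C/L$.

For $y\ge1$, put $y'=y+(\log k)/\lambda_*$ and $\chi(y)=\min(1,y-1)$. Compare in turn
$$y+H_k/\lambda_*,\qquad y'+G/\lambda_*,\qquad y'+y'G/L,\qquad y'e^{G/L}.$$
The three estimates give
$$\|P_k*\delta_y-Q\delta_{y'}\|\le C\big(L^{-1/3}+\chi(y)\big).\tag{7}$$

**Step 2: one scale.** Integrate (7) against $f_i$. Since $\chi$ is nondecreasing and bounded by one,
$$\int\chi\,df_i\le\int\chi\,d(P_k*f_i)\le\int\chi u_i+\|u_i-P_k*f_i\|.$$
Put $\zeta(t)=L^{-1/3}+(t-1)+\mathbf 1_{t\le1+\tau}$. Proposition 8 now yields
$$\Delta(\omega\mu_i)\le C\int\zeta\omega\,d\mu_i+Ce^{-K/2}/N .$$
Apply this to $X/s$ and use dilation invariance. For every $s>0$,
$$\Delta\big(\omega(\cdot/s)\mu_i\big)\le C\int(\zeta\omega)(t/s)\,d\mu_i(t)+\frac{Ce^{-K/2}}N.\tag{8}$$

**Step 3: averaging over scales.** Let $a=\int_1^\infty\omega(t)\,dt/t$. Since $1/t\ge e^{-(t-1)}$, we have $a\ge1/(K+1)$. For every $t>0$,
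$$\int_0^\infty\omega(t/s)\frac{ds}{as}=1,\qquad\int_0^\infty(\zeta\omega)(t/s)\frac{ds}{as}\le L^{-1/3}+(K+1)(K^{-2}+\tau)\le CL^{-1/3}.\tag{9}$$
In particular, $\mu_i=\int\omega(\cdot/s)\mu_i\,ds/(as)$ as an integral in $L^1$.

Let $\sigma_i=|v_i|$. We discard from this integral the scales outside $I_i=[\sigma_iN^{-3},\sigma_iN]$. The discarded mass, summed over $i$, is at most $C/N$, for two reasons:

- $\sum_iP\big(X_i>0,\ X_i/\sigma_i\notin[N^{-2},N]\big)\le C/N$.
- If $t/\sigma_i\in[N^{-2},N]$, then the scales $s\notin I_i$ contribute at most $a^{-1}\int_N^\infty\omega(y)\,dy/y\le C/N$ to the first integral in (9).

Since $\int_{I_i}ds/s=2L$, sublinearity together with (8) and (9) gives
$$\sum_i\Delta(\mu_i)\le CL^{-1/3}+CL(K+1)e^{-K/2}+C/N\le CL^{-1/3}.$$

**Step 4: singular covariances.** Apply (6) to $X+\varepsilon Z$, where $Z$ is an independent standard Gaussian vector. As $\varepsilon\to0$, the maximizing index and the maximum converge jointly in law to $(J,M)$. So $\mu_i^\varepsilon\to\mu_i$ vaguely on $(0,\infty)$.

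Nearly optimal measures $\pi_i^\varepsilon$ have bounded mass, so they converge vaguely along a subsequence to measures $\pi_i$. The kernel $Q$ preserves $C_0(0,\infty)$, so $Q\pi_i^\varepsilon\to Q\pi_i$ vaguely. The total variation norm is lower semicontinuous under vague convergence. This proves (6) in general. ∎

## 4. Consequences

**Proof of Corollary 2.** For fixed $x$, Theorem 1 gives
$$P\big(M\le m(1+x/L)\big)=E\exp\big(-(R/m)^L(1+x/L)^{-L}\big)+o(1).$$
Pass to a subsequence along which $(R/m)^L$ converges in law to some $\Lambda$ in the compact space $[0,\infty]$. If the limiting distribution function is proper, then $0<\Lambda<\infty$ almost surely, and we take $S=\log\Lambda$. ∎

**Proof of Corollary 3.** (a) Only sufficiency needs proof. Apply Corollary 2 with $m=t_N\sim\sqrt L$. The union bound gives $1-E\exp(-\Lambda e^{-x})\le e^{-x}$. Multiplying by $e^x$ and letting $x\to\infty$ shows that $E\Lambda\le1$. The hypothesis says that $Ee^{-\Lambda}=e^{-1}$. The equality case of Jensen's inequality then forces $\Lambda=1$ for every subsequential limit.

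(b) Let $E_i$ be independent standard exponentials, independent of $X$, and put $M^*=\max_iX_iE_i^{-1/q}$. Then
$$E\exp\Big(-s\sum_i(X_i)_+^q\Big)=P(M^*\le s^{-1/q}).$$
Given $(E_i)$, the variable $M^*$ is the maximum of a centered Gaussian vector. By (6) and sublinearity of $\Delta$, the law of $M^*_+$ is within $CL^{-1/3}$ of that of some $Re^{G/L}$. Take $\Lambda=R^L$. ∎

**Proof of Theorem 4.** Sharpness follows from the classical limit for independent normals, which holds with convergence of moments [18]. Recall that $\operatorname{Var}G=\pi^2/6$ and that the Gumbel density has maximum $1/e$.

*(a)* A density bound passes to weak limits, so we may assume that $X$ is nonsingular. For $t>0$, let $b=b_i(t)=E[g\mid J=i,\ M=t]$. The slices $F_i\cap\{M=t\}$ are dilates of one another, so $b_i(t)$ is continuous in $t$. Lemma 6 thus holds pointwise and gives
$$p_i'(t)\ge-\langle w,b\rangle\,p_i(t)$$
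for every $w\in F_i$ with $M(w)=1$. Take $w=b/t$ and put $a_i(t)=tp_i(t)$. Then $ta_i'\ge-|b|^2a_i$.

The argument for (1), applied in the hyperplane $\langle v_i,x\rangle=t$, gives $p_i(t)\le\sigma_i^{-1}e^{-|b|^2/2}$. Since $t/\sigma_i\le|b|$, it follows that $a_i\le|b|e^{-|b|^2/2}$. Treating the cases $|b|^2\le2L$ and $|b|^2>2L$ separately, we get
$$ta_i'\ge-2La_i-(2L)^{3/2}N^{-2}.$$

The density of $L\log M$ on the event $\{M>0\}$ is $\rho(x)=L^{-1}\sum_ia_i(e^{x/L})$. It therefore satisfies $\rho'\ge-2\rho-C/N$. With Theorem 1, this gives, for $0<h<1$,
$$h\big(e^{-2h}\rho(x)-C/N\big)\le\int_x^{x+h}\rho\le h/e+CL^{-1/3}.$$
Choosing $h=L^{-1/6}$ yields $\rho\le1/e+CL^{-1/6}$, which is (a).

*(b)* We may assume $m=EM>0$. Along any sequence for which $L(M-m)/m$ has bounded variance, these variables are tight. Each limit point is of the form $G+S$, so Fatou's lemma gives the bound.

*(c)* Suppose $L\operatorname{Var}M\to v<\infty$ along a sequence. An arbitrarily small perturbation preserving unit variances lets us assume that $X$ is nonsingular. Put $m=EM$, so $0\le m\le\sqrt L$.

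By [6, Theorem 3], $P(|M-m|\le\varepsilon)\le4\varepsilon(m+1)$ for all $\varepsilon>0$. With Chebyshev's inequality, this shows that $m/\sqrt L$ stays away from zero. Passing to a subsequence, we may assume
$$m/\sqrt L\to\alpha\in(0,1],\qquad\sqrt L\,(M-m)\Rightarrow Y .$$

Fix $k$ and apply Proposition 8 to $X/s$, with
$$s=m(1-L^{-3/4}),\qquad\lambda_1=s^2(1+L^{-1/4})+K .$$
We have $M/s=1+L^{-3/4}+O_P(1/L)$ and $\tau=O(1/L)$. Hence $E\,\omega(M/s)\to1$ and $P(M/s\le1+\tau)\to0$.

All the vectors $v_i$ representing $X/s$ have length $1/s$. So $w=s^2v_i$ lies in $F_i$, with $\langle v_i,w\rangle=1$ and $|w|^2=s^2$. Thus $\{i\}$ is $\lambda_1$-admissible whenever $\langle v_i,b_i\rangle\le1+L^{-1/4}$. Moreover,
$$\sum_i\|u_i\|\big(\langle v_i,b_i\rangle-1\big)=E\big[(M/s-1)\,\omega(M/s)\big]\le1/K,$$
and every term of this sum is nonnegative. Therefore $\sum_i\kappa_i\le L^{-1/4}$.

Summing Proposition 8 over $i$, we find that the law of $M/s$ is within $o(1)$ of $P_k*\sum_if_i$. Now multiply by $s\sqrt L$, recenter, and pass to the limit. This gives
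$$Y\overset d=\frac{E_1}\alpha+\alpha\sum_{n=2}^k\frac{E_n}n+S_k,$$
with independent summands. The remainders are tight because both the totals and the exponential sums are tight.

Since $k$ is arbitrary,
$$v\ge\operatorname{Var}Y\ge\alpha^{-2}+\alpha^2\Big(\frac{\pi^2}6-1\Big)\ge\frac{\pi^2}6 .$$
Because $\pi^2/6-1<1$, the last inequality is strict unless $\alpha=1$.

If $v=\pi^2/6$, then $\alpha=1$, and Corollary 2 gives $Y\overset d=G+S$ with $\operatorname{Var}S=0$. The bounded second moments give $EY=0$, so $S=-EG$. ∎

## 5. Proof of Theorem 5

As in [10], write
$$X_{ij}=\sqrt r\,(\xi_i+\xi_j)+\sqrt\delta\,\xi_{ij}$$
with independent standard normals, and truncate the $\xi_i$. We place the truncation at the level of their maximum.

Put $\ell=\log n$ and $\eta=\delta\ell\to\infty$. Suppose first that $\delta\sqrt\ell$ is bounded, so that $\theta_n\asymp\delta\sqrt\ell$. Fix $x\in\mathbb R$ and $\varepsilon\in(0,1)$, on which implied constants may depend. Define $y$ and $z$ by
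$$y=t_N+\frac{x+\log\theta_n}{2\sqrt\ell},\qquad n\bar\Phi(z)=\varepsilon .$$
Mills' ratio gives
$$N\theta_n\bar\Phi(y)\to e^{-x},\qquad y^2=2z^2+2\log\eta+O(1).$$
Thus $y-\sqrt2z=o(\delta\sqrt\ell)$. Since $y\sim2\sqrt\ell$, it follows that
$$y-\sqrt{1-\delta}\,\sqrt2z\sim\delta\sqrt\ell,\qquad\sqrt2z-\sqrt{1-\delta}\,y\sim\delta\sqrt\ell.\tag{10}$$

Let
$$q_{ij}=\mathbf 1_{\xi_i,\xi_j\le z}\,P(X_{ij}>y\mid\xi_i,\xi_j),\qquad W=\sum_{i<j}q_{ij}.$$
By (10), $q_{ij}\le q_*:=\bar\Phi\big((1+o(1))\sqrt\eta\big)\to0$.

*The mean of $W$.* There are standard normals $Z,Z'$, with $X_{12},Z,Z'$ independent, such that
$$\frac{\xi_1-\xi_2}{\sqrt2}=Z,\qquad\frac{\xi_1+\xi_2}{\sqrt2}=\sqrt{1-\delta}\,X_{12}+\sqrt\delta\,Z'.$$
The event $\{\xi_1,\xi_2\le z\}$ is then
$$|Z|\le\sqrt2z-\sqrt{1-\delta}\,X_{12}-\sqrt\delta\,Z'.$$
We have $E[X_{12}-y\mid X_{12}>y]\le1/y$ and $1/y+\sqrt\delta=o(\delta\sqrt\ell)$. By (10), conditionally on $X_{12}>y$, the right side equals $\delta\sqrt\ell$ up to an $L^1$ error of $o(\delta\sqrt\ell)$. The distribution function of $|Z|$ is Lipschitz, so
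$$P(\xi_1,\xi_2\le z\mid X_{12}>y)\sim\theta_n .$$
Hence $EW\to e^{-x}$.

*The variance of $W$.* The identity
$$\frac{(y-\sqrt rz)^2}{1-r}=y^2-z^2+\frac{(z-\sqrt ry)^2}{1-r}$$
gives
$$E[q_{12}\mid\xi_1]\le\bar\Phi\Big(\frac{y-\sqrt rz}{\sqrt{1-r}}\Big)\le\bar\Phi\big(\sqrt{y^2-z^2}\big)=O\Big(\frac1{n\eta}\Big).$$
Terms with disjoint indices are independent, and $q_{12},q_{13}$ are independent given $\xi_1$. Therefore
$$\operatorname{Var}W\le\big(q_*+O(1/\eta)\big)EW\to0 .$$

*Conclusion.* It follows that $\prod_{i<j}(1-q_{ij})\to\exp(-e^{-x})$ in probability. This product equals $P(M\le y\mid\xi_1,\dots,\xi_n)$ outside the event $\{\max_i\xi_i>z\}$, which has probability at most $\varepsilon$. Letting $\varepsilon\to0$ proves the limit when $\delta\sqrt\ell$ is bounded.

By Slepian's inequality [3], the distribution function of $M$ is nonincreasing in $\delta$. If $\delta\sqrt\ell\to\infty$, compare with $\delta=1$ and with $\delta=c/\sqrt\ell$, and let $c\to\infty$. This gives $2\sqrt\ell\,(M-t_N)\Rightarrow G$. A subsequence argument now proves the first assertion in general.

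Finally, if $\delta\sqrt\ell\le c$ along a subsequence, for some $c>0$, the same comparison gives along it
$$\liminf P(M\le t_N)\ge\exp\big(-(2\Phi(c)-1)\big)>e^{-1}.$$
This proves the necessity of $\delta\sqrt{\log n}\to\infty$. ∎
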